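\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathsf F}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}

\title[Shortest paths in critical percolation via FK planar maps]{Shortest paths in critical percolation via the Fortuin--Kasteleyn model on a random planar map}
\author{Claude}
\date{Autonomous unpublished manuscript}

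\begin{document}

\begin{abstract}
Aizenman and Burchard (1999) showed that an open path of diameter $N$ in critical planar percolation has at least $N^{1+c}$ sites with high probability, for an unspecified $c>0$. We prove that on the triangular lattice it has at least $N^{17/16-o(1)}$ sites, and that all scaling limits of open paths have Hausdorff dimension at least $17/16$. These statements follow from a result for the conformal loop ensemble with any $\kappa\in(4,8)$: a Jordan curve which no loop crosses has dimension at least $\frac12+\frac{3\kappa}{32}$. The proof goes through the critical Fortuin--Kasteleyn model on a random planar map, where distances inside a cluster evolve along each loop as a random walk. Using the scaling limit for cone times of Gwynne, Mao, and Sun, we turn these distances into a H\"older continuous function of Liouville quantum gravity time, and we show that every such curve meets an interval of its level sets.
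\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A critical Fortuin--Kasteleyn (FK) planar map with parameter $q\in(0,4)$ is a planar map $M$ with a set $S$ of its edges, weighted by a factor $\sqrt q$ for each loop separating a cluster of $S$ from a dual cluster. Its continuum counterpart is a conformal loop ensemble CLE$_\kappa$ on an independent $\gamma$-Liouville quantum gravity (LQG) surface, where $q=2+2\cos(8\pi/\kappa)$, $\kappa\in(4,8)$, and $\gamma=4/\sqrt\kappa$. Sheffield~\cite{She16} encoded $(M,S)$ by a random word, and proved that an associated walk converges to the Brownian motion which encodes the continuum object in~\cite{DMS}. Gwynne, Mao, and Sun~\cite{GMS} proved that the times at which the word closes a loop converge to the cone times of this Brownian motion. Convergence under a conformal embedding and as a metric space is the subject of the recent preprints~\cite{OAI1,OAI2}, which we do not use.

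A main reason for studying such models is the Knizhnik--Polyakov--Zamolodchikov (KPZ) relation, by which exponents computed on a random map yield exponents on a Euclidean lattice. In this paper we apply this idea to the \emph{chemical distance exponent} $d_{\min}$ of critical planar percolation, which is the number such that the shortest open crossing of a box of side $N$ has $N^{d_{\min}+o(1)}$ sites. To determine it is a problem on Schramm's list~\cite{Sch07}. Simulations give $d_{\min}\approx1.1308$~\cite{ZYDZ}, and there is no accepted conjecture for the exact value.

The following is known. Building on a question studied by Kesten and Zhang~\cite{KZ}, Aizenman and Burchard~\cite{AB} proved that $d_{\min}>1$. The lowest crossing has $N^{4/3+o(1)}$ sites~\cite{MZ}, and Damron, Hanson, and Sosoe~\cite{DHS} proved that $d_{\min}<4/3$. In both strict inequalities the gain is an unspecified small constant. Miller and Yuan~\cite{MY} constructed the continuum chemical metric, and \DJ{}ankovi\'c, Markering, Miller, and Yuan~\cite{DMMY} showed that it is the scaling limit of the lattice metric. To our knowledge, no explicit lower bound larger than the trivial bound $1$ has been proved. We will show that
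\[
d_{\min}\ \geq\ \frac{17}{16}.
\]
See Theorem~\ref{thm-perc} for the precise statement, and Theorem~\ref{thm-cle} for the underlying result on CLE$_\kappa$.

The number $17/16$ arises as follows. A macroscopic loop in an FK map of size $n$ has length about $n^{\kappa/8}$. A cluster is a random map whose faces are bounded by loops, and in such a map the distance to a marked vertex changes along each face like a random walk. So distances inside a cluster are of order $n^{\kappa/16}$. The KPZ relation converts the exponent $\kappa/16$ into $\frac12+\frac{3\kappa}{32}$, which is $17/16$ when $\kappa=6$. This does not compute $d_{\min}$, since KPZ applies to sets which are independent of the LQG field, and a shortest path in the map depends on the field. But a \emph{Euclidean} shortest path is independent of the field, and in the map it cannot be shorter than a shortest path of the map. This should give an inequality.

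To make the argument rigorous we have to compare two metrics which live on different graphs, and which are not continuous functions of the loops. We do this by transporting cuts instead of paths. We show that distances inside clusters, read along Sheffield's space-filling path, are H\"older continuous with any exponent below $\kappa/16$, uniformly in $n$. The boundaries of metric balls then give a one-parameter family of cuts. The cone time theorem of~\cite{GMS} lets us pass to the limit and conclude that a circuit which avoids crossing the CLE loops must meet an interval's worth of these cuts.

We do not determine $d_{\min}$, and the simulations indicate that our bound is not sharp. It accounts for a little under half of the numerical value of $d_{\min}-1$.

We close with the sources of the ideas we use. The random walk description of distances along a face is due to Bouttier, Di Francesco, and Guitter~\cite{BDG,BG}. It underlies the theory of maps with large faces~\cite{LGM,CMR}, whose relation to loop models and percolation clusters is developed in~\cite{BBG,BCM}. In~\cite{GHS19}, the KPZ relation for a straight line is used to bound a distance exponent of LQG; we use the same kind of comparison in the opposite direction. Bounds on unknown distance exponents are derived from a solvable random map in~\cite{DG}. Bounding a dimension from below by means of a non-constant Lipschitz or H\"older function is a classical device; see~\cite{BGH} for recent uses in random geometry. The value $17/16$ was once proposed for $d_{\min}$ on non-rigorous grounds~\cite{Lar}.

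\subsection{Inventory accumulation model}\label{sec-word}

Fix $\kappa\in(4,8)$, let $q$ and $\gamma$ be as above, and set
\[
p:=\frac{\sqrt q}{2+\sqrt q},\qquad \mu:=\frac\kappa8 .
\]
Let $X=(X_i)_{i\in\ZZ}$ be iid letters. A letter is a hamburger or a cheeseburger with probability $1/4$ each, a hamburger order or a cheeseburger order with probability $(1-p)/4$ each, and a flexible order $\F$ with probability $p/2$. An order consumes the latest unconsumed burger of its type, and $\F$ consumes the latest unconsumed burger of either type. Almost surely each $i$ is matched in this way to some $\phi(i)$. We write $X(i,j)$ for the word formed by those of $X_i,\dots,X_j$ whose matches lie outside $[i,j]$.

Let $d$ be the walk with $d(0)=0$ which steps up at each hamburger and down at the match of each hamburger. Define $d^*$ likewise with cheeseburgers. Then $X(i+1,j)$ contains $d(j)-\min_{[i,j]}d$ hamburgers, and $d(i)-\min_{[i,j]}d$ of its orders are matched to hamburgers. By~\cite[Theorem 2.5]{She16},
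\begin{equation}\label{eqn-sheffield}
Z^n:=n^{-1/2}(d,d^*)(n\,\cdot)\longrightarrow Z=(U,V)
\end{equation}
in law, where $Z$ is a non-degenerate two-sided planar Brownian motion. For $t\geq1$ let
\begin{equation}\label{eqn-rv}
b(t):=\PP\big(X_0=\F,\ \phi(0)\leq-t\big)^{-1},\qquad u(t):=\PP\big(X(1,t)\text{ contains no }\F\big).
\end{equation}
By~\cite[Proposition 6.1 and Corollary 6.3]{GMS}, $b$ is regularly varying with index $\mu$ and $u$ is regularly varying with index $-(1-\mu)$. We will use Potter's bounds for these functions without comment.

If $X_i=\F$, we call $[\phi(i),i-1]\cap\ZZ$ an \emph{$\F$-interval}. Its \emph{type} is the type of the burger $X_{\phi(i)}$. The word $X(\phi(i),i)$ consists of non-flexible orders of the other type. In particular two pairs $\{\phi(i),i\}$ of this kind never interlace, and two $\F$-intervals are nested or disjoint.

The word encodes the infinite-volume FK planar map $(M,S)$, which is the local limit of the finite ones~\cite{She16,Chen}. Let $Q$ be the quadrangulation whose edges are the corners of $M$. The loops are disjoint Jordan curves, each edge of $Q$ is crossed by exactly one loop, and each component of the complement of the loops contains exactly one primal or dual cluster. We use the following properties of the encoding; see~\cite[Section 4]{She16},~\cite[Section 2]{GMS}, and~\cite{BLR}.
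\begin{enumerate}[(B1)]
\item The edges of $Q$ are enumerated as $(\lambda(i))_{i\in\ZZ}$, and consecutive edges share a vertex. Let $x(i)$ be the primal endpoint of $\lambda(i)$. Then $x(\cdot)$ is the contour walk of a spanning tree $\mathsf T$ of $M$, and $x(i)=x(j)$ if and only if $d(i)=d(j)=\min_{[i,j]}d$. The edges of $\mathsf T\setminus S$ are those whose hamburger is matched to an $\F$.
\item Loops are in bijection with $\F$-intervals. The \emph{times} of the loop of $I$ are the elements of $I$ which lie in no smaller $\F$-interval. The loop crosses the corresponding edges $\lambda(j)$ in increasing order of $j$. The number of its times is its \emph{length}.
\item Each primal cluster is finite and is connected in $\mathsf T\cap S$. If it contains $x(j)$ for some $j$ in an $\F$-interval $I$ of hamburger type, then it is visited by $x(\cdot)$ only during $I$.
\end{enumerate}
The same statements hold for the dual map, with the two types of burger exchanged.

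\subsection{Cone times and CLE loops}\label{sec-cone}

A time $t$ is a \emph{$\pi/2$-cone time} if there is $t'<t$ such that $U\geq U(t)$ and $V\geq V(t)$ on $[t',t]$. If $t'$ is minimal, we call $[t',t]$ a \emph{cone interval}. Almost surely, the interiors of two cone intervals are nested or disjoint, two distinct nested cone intervals have no common endpoint, and each rational time lies in arbitrarily short cone intervals. We use~\cite[Theorem 1.8]{GMS} in the following form.

\begin{thm}[Gwynne, Mao, Sun]\label{thm-gms}
There is a coupling of copies $X^n$ of $X$ with $Z$ in which the following hold a.s. Here the $\F$-intervals of $X^n$ are rescaled by $n^{-1}$.
\begin{enumerate}
\item $Z^n\to Z$ uniformly on compact sets.
\item Every non-degenerate bounded subsequential limit of $\F$-intervals is a cone interval.
\item Let $J$ be a bounded open interval with rational endpoints. Every cone interval in $J$ is contained in a cone interval in $J$ which is a limit of $\F$-intervals.
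\item For each $T$ there is $T'$ such that for all large $n$, there are $\F$-intervals of both types which contain $[-T,T]$ and are contained in $[-T',T']$.
\end{enumerate}
\end{thm}

The last statement follows from the convergence of maximal cone intervals and their directions in~\cite{GMS}, together with Brownian scaling and the zero-one law.

By~\cite{DMS}, $Z$ is a constant multiple of the boundary length process of a whole-plane space-filling SLE$_\kappa$ curve $\eta:\RR\to\CC$ on a $\gamma$-quantum cone $(\CC,h,0,\infty)$. The curve is continuous, tends to $\infty$ at both ends, and is parametrized by the LQG area measure $\mathcal A_h$. Viewed modulo parametrization, it is independent of $h$. We use the circle average embedding, so that on the unit disk $h$ has the law of a whole-plane Gaussian free field minus $\gamma\log|\cdot|$.

For a cone interval $I$, let $S_I$ be obtained from $I$ by removing the interiors of all the smaller cone intervals it contains. We need the following known facts.
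\begin{enumerate}[(L1)]
\item Each point has finitely many preimages under $\eta$. The relation $\eta(s)=\eta(t)$ is the equivalence relation generated by the pairs with $U(s)=U(t)=\min_{[s,t]}U$ and the pairs with $V(s)=V(t)=\min_{[s,t]}V$~\cite{DMS,GHM}.
\item By (L1), $\eta|_{S_I}$ is a closed curve. The non-constant curves of this form are the loops of a whole-plane CLE$_\kappa$, which we call $\Gamma$. It is determined by $\eta$ modulo parametrization. This is the construction of CLE from its exploration tree~\cite{She09}, expressed in terms of $Z$; see~\cite{GHS23}, and~\cite[Section 6]{BHS} for $\kappa=6$.
\item The law of $\Gamma$ is invariant under translations and scaling, and its loops are dense in $\CC$. Any two loops are joined by a finite chain of loops in which consecutive loops intersect. Two distinct loops which intersect do so at infinitely many points. Such a point is not a double point of either loop, and lies on no third loop. See~\cite{CN} for $\kappa=6$, and~\cite{She09,MSW,MW,GMQ} in general.
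\end{enumerate}

\subsection{Barriers for CLE}

\begin{defn}\label{def-barrier}
A compact set $P\subset\CC$ is a \emph{barrier between} two open disks $D_1,D_2$ if $\CC\setminus P$ is the disjoint union of open sets $O_1\supset D_1$ and $O_2\supset D_2$ such that no loop of $\Gamma$ meets both $O_1$ and $O_2$.
\end{defn}

The basic example is a Jordan curve which no loop crosses. Write $\HH^\alpha(P)$ for the Hausdorff content of $P$, that is, the infimum of $\sum_i(\diam E_i)^\alpha$ over countable covers $(E_i)$ of $P$.

\begin{thm}\label{thm-cle}
Let $\kappa\in(4,8)$ and $0<\alpha<\frac12+\frac{3\kappa}{32}$. Almost surely, for all open disks $D_1,D_2,D$,
\[
\inf\big\{\HH^\alpha(P):P\subset D\text{ is a barrier between $D_1$ and $D_2$}\big\}>0 .
\]
In particular, a.s.\ every barrier has Hausdorff dimension at least $\frac12+\frac{3\kappa}{32}$.
\end{thm}

The boundary of a complementary component of a loop is a barrier of dimension $1+2/\kappa$, so the bound is asymptotically sharp as $\kappa\to8$. For $\kappa\leq16/3$ we have $\alpha<1$, and the theorem is trivial, since $P$ meets every segment from $D_1$ to $D_2$. From now on we assume that $\kappa>16/3$, or equivalently that
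\begin{equation}\label{eqn-mu}
1-\mu<\mu/2 .
\end{equation}

\subsection{Implications for critical percolation}

Consider site percolation with parameter $1/2$ on the triangular lattice $\TT=\ZZ+e^{i\pi/3}\ZZ$. Write $B_r$ for the disk of radius $r$ centered at $0$.

\begin{thm}\label{thm-perc}
For each $\zeta>0$ there is $c>0$ such that the following holds for all large $N$. With probability at least $1-e^{-N^c}$, every open path which starts in $B_N$ and has diameter at least $N$ contains at least $N^{17/16-\zeta}$ sites.
\end{thm}

The error probability is smaller than any power of $N$, so the bound survives conditioning on a crossing, on an arm event, or on a connection between two given sites at distance $N$.

By~\cite{AB}, the collection of simple open paths on $\delta\TT$ in a bounded region has subsequential limits in law as $\delta\to0$. Here curves are compared in the uniform metric modulo parametrization, and collections of curves in the associated Hausdorff metric.

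\begin{thm}\label{thm-curves}
In any such subsequential limit, a.s.\ every non-constant curve has Hausdorff dimension at least $17/16$.
\end{thm}

\subsection{Basic notation}\label{sec-notation}

We write $a\preceq a'$ if $a\leq Ca'$ for a constant $C$ which does not depend on the scales under consideration, and $a\asymp a'$ if also $a'\preceq a$. A \emph{dyadic interval} is a set $[k2^m,(k+1)2^m)\cap\ZZ$ with $m\geq0$.

A statement which depends on $n$ and on a constant $A$ \emph{holds with high probability} if the $\liminf$ of its probability as $n\to\infty$ tends to $1$ as $A\to\infty$. The value of $A$ may change from line to line.

\subsection{Outline}

In Section~\ref{sec-perc} we deduce Theorems~\ref{thm-perc} and~\ref{thm-curves} from Theorem~\ref{thm-cle}. The remaining sections prove Theorem~\ref{thm-cle}. Section~\ref{sec-estimates} contains estimates for the word, concerning lengths of loops and nested $\F$-intervals. In Section~\ref{sec-labels} we define the process of distances inside clusters and prove its H\"older continuity. In Section~\ref{sec-barriers} we pass to the limit, show that a barrier meets an interval of level sets, and apply the KPZ computation.

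\section{Lower bounds for open paths}\label{sec-perc}

In this section we assume Theorem~\ref{thm-cle} with $\kappa=6$, and we fix $\alpha\in(1,17/16)$. For $\ep>0$, let $\HH^\alpha_\ep(P)$ be the infimum of $\sum_i(\ep\vee\diam E_i)^\alpha$ over finite covers $(E_i)$ of $P$. This quantity is subadditive and invariant under isometries. We write $\PP_\delta$ for percolation on $\delta\TT$.

\subsection{Circuits and paths}

\begin{lem}\label{lem-circuit}
Fix $R\geq1$. Let $G_R(\varrho,\ep)$ be the event that some open circuit $P\subset B_{3R}\setminus B_R$ surrounds the origin and satisfies $\HH_\ep^\alpha(P)\leq\varrho$. Then
\[
\lim_{\varrho\to0}\ \sup_{\ep>0}\ \limsup_{\delta\to0}\ \PP_\delta\big(G_R(\varrho,\ep)\big)=0.
\]
\end{lem}

\begin{proof}
Such a circuit is covered by closed dyadic squares of side at least $\ep$ for which the $\alpha$th powers of the diameters sum to at most $C\varrho$. If $\varrho$ is small, their union $P'$ lies in $B_{4R}\setminus B_{R/2}$. Let $O_1$ and $O_2$ be the parts of $\CC\setminus P'$ inside and outside the circuit. No percolation interface meets both of them.

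For fixed $\ep$ there are only finitely many possible triples $(P',O_1,O_2)$. For each of them, the condition that no loop meets both open sets is closed under convergence of loop collections. The interfaces converge in law to CLE$_6$~\cite{CN}. Hence the $\limsup$ is at most the probability that some finite union $P'\subset B_{4R}$ of dyadic squares with $\HH^\alpha(P')\leq C\varrho$ is a barrier between $B_{R/2}$ and a fixed disk outside $B_{4R}$. This bound does not involve $\ep$, and it tends to $0$ with $\varrho$ by Theorem~\ref{thm-cle}.
\end{proof}

To pass from circuits to arbitrary paths, we glue together translated and rotated copies of a path.

\begin{lem}\label{lem-path}
Fix a disk $B$. Let $G'(\varrho,\ep)$ be the event that some open path $P\subset B$ has diameter at least $1/2$ and satisfies $\HH_\ep^\alpha(P)\leq\varrho$. Then
\[
\lim_{\varrho\to0}\ \sup_{\ep>0}\ \limsup_{\delta\to0}\ \PP_\delta\big(G'(\varrho,\ep)\big)=0.
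\]
\end{lem}

\begin{proof}
Suppose not. Then there are $\varrho_k\to0$, $\ep_k>0$, and $\delta_k\to0$ such that $\PP_{\delta_k}(G'(\varrho_k,\ep_k))$ is bounded away from $0$. Each $\delta_k$ can be taken as small as we wish, so by Lemma~\ref{lem-circuit} and a diagonal choice we can also arrange that
\begin{equation}\label{eqn-no-circuit}
\PP_{\delta_k}\big(G_R(\varrho_k^{1/2},\ep_k)\big)\to0\qquad\text{for every }R\in\mathbb N.
\end{equation}
Call an open path \emph{short} if its $\HH^\alpha_{\ep_k}$-content is at most $\varrho_k$. On $G'(\varrho_k,\ep_k)$, select a short simple path in $B$ whose endpoints are at distance at least $1/2$. By~\cite{AB}, the laws of these paths converge along a subsequence to a non-zero finite measure on curves. The one-arm probability tends to $0$, so almost every curve for this measure has zero area. Fix a curve $\sigma:[0,1]\to\CC$ in the support which has zero area and distinct endpoints. Let $\sigma':=e^{i\pi/3}\sigma$ and $g(s,t):=\sigma(s)-\sigma'(t)$.

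We claim that $g(\partial[0,1]^2)$ has non-zero winding number around some point $v$ not on it. Extend $\sigma$ to $\RR$ by $\sigma(s+1)=\sigma(s)+\sigma(1)-\sigma(0)$, and extend $\sigma'$ and $g$ accordingly. Then $g$ is at bounded distance from a linear isomorphism $\RR^2\to\CC$, so it is proper and has degree $\pm1$. The image of the grid lines has zero area. At a point outside this image, the degree is the sum of the winding numbers of the images of the boundaries of the unit squares. These images are translates of $g(\partial[0,1]^2)$, which proves the claim.

Winding numbers are stable under uniform perturbations. So there is $r\in(0,1)$ such that a curve within distance $r$ of $\sigma+z$ must intersect a curve within distance $r$ of $\sigma'+v+z'$ whenever $|z-z'|<r$. Take a large integer $R$, and points $z_1,\dots,z_m$ in cyclic order on $\partial B_{2R}$ with consecutive distances less than $r$. For each $j$, consider the event that there is a short open path within distance $r$ of $\sigma+z_j$, and the same event for $\sigma'+v+z_j$. These $2m$ events are increasing. By the choice of $\sigma$ and the symmetries of the lattice, their probabilities are bounded away from $0$ along our subsequence. By the FKG inequality the same holds for their intersection.

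On the intersection the $2m$ paths meet one another in cyclic order, and each stays within a distance of $z_j$ which does not depend on $R$. If $R$ is large, their union therefore contains an open circuit around the origin in $B_{3R}\setminus B_R$. Its content is at most $2m\varrho_k$, which contradicts~\eqref{eqn-no-circuit}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm-perc} and~\ref{thm-curves}}

\begin{proof}[Proof of Theorem~\ref{thm-curves}]
Fix $\varrho>0$. A compact set $P$ of Hausdorff dimension less than $\alpha$ satisfies $\HH^\alpha_\ep(P)<\varrho$ for all small $\ep$. For fixed $\ep$, it is an open condition on a collection of curves that it contains a curve $P$ in a given open disk with $\diam P>1/2$ and $\HH^\alpha_\ep(P)<\varrho$. By Lemma~\ref{lem-path}, the limiting collection a.s.\ has no curve of diameter more than $1/2$ and dimension less than $\alpha$. Smaller curves are handled by rescaling the lattice. Now let $\alpha\uparrow17/16$.
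\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-perc}]
We use a standard renormalization argument. Partition $\TT$ into $n\times n$ rhombi, which we call $n$-boxes. For such a box $\Lambda$, let $\widehat\Lambda$ be its union with its eight neighbors. A \emph{crossing} of $\Lambda$ is an open path in $\widehat\Lambda$ from $\Lambda$ to a site adjacent to the complement of $\widehat\Lambda$. Given $L\geq1$, call $\Lambda$ \emph{bad} if it has a crossing with fewer than $L$ sites. Say that $L$ is \emph{admissible for $n$} if an $n$-box is bad with probability at most $p_0$. The value $L=1$ is always admissible.

Boxes with disjoint sets $\widehat\Lambda$ are bad independently, and the number of connected sets of $m$ boxes containing a given box is at most exponential in $m$. We can thus fix $p_0$ so that for admissible $L$,
\begin{equation}\label{eqn-peierls}
\PP\big(\text{some connected set of $m$ boxes containing a given box has at least $m/2$ bad boxes}\big)\leq2^{-m}.
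\end{equation}
An open path which is not contained in any $\widehat\Lambda$ contains a crossing of every box that it meets. Each site lies in nine of the sets $\widehat\Lambda$. So if the path meets $m$ boxes, of which fewer than half are bad, then it has at least $mL/18$ sites.

Let $K$ be a large integer, and apply Lemma~\ref{lem-path} with $\delta=1/(Kn)$ and $\ep=2/K$. We get $\varrho>0$, not depending on $K$, and $n_0=n_0(K)$ with the following property. For $n\geq n_0$, with probability at least $1-p_0/2$, every crossing of a given $Kn$-box meets at least $\varrho(K/2)^\alpha$ of the $n$-boxes. Such a crossing always meets at least $K$ of them, and $9K^2\sum_{m\geq K}2^{-m}\leq p_0/2$ for large $K$. Therefore, if $L$ is admissible for $n\geq n_0$, then $\varrho(K/2)^\alpha L/18$ is admissible for $Kn$.

Given $\zeta'\in(0,1)$, choose $K$ so large that $\varrho(K/2)^\alpha/18\geq K^{\alpha-\zeta'}$. By induction, $L_j:=K^{j(\alpha-\zeta')}$ is admissible for $n_j:=n_0K^j$. Given $N$, take the largest $j$ with $n_j\leq N^{1-\zeta'}$. A path of diameter at least $N$ meets at least $N^{\zeta'}/2$ of the $n_j$-boxes. By~\eqref{eqn-peierls}, outside an event of probability at most $CN^22^{-N^{\zeta'}/2}$, every such open path starting in $B_N$ has at least $L_j\succeq N^{(1-\zeta')(\alpha-\zeta')}$ sites. It remains to take $\alpha$ close to $17/16$ and $\zeta'$ small.
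\end{proof}

\section{Probabilistic estimates}\label{sec-estimates}

This section concerns only the word $X$. We have no rate of convergence in Theorem~\ref{thm-gms}, so we will send $n\to\infty$ before looking at small scales. All of the estimates must therefore be uniform in $n$, with no losses of the form $n^{o(1)}$.

\subsection{Lengths of loops}\label{sec-lengths}

Say that a time $i\leq y$ is \emph{visible from $y$} if every $\F$-interval which contains $i$ also contains $y$. If $i$ is visible, the preceding visible time is $i-1$ when $X_i\neq\F$, and $\phi(i)-1$ when $X_i=\F$. So the words between consecutive visible times are iid, and the length of such a word exceeds $t$ with probability $1/b(t)$. For $J=[y-t,y)$, let $R(J)$ be the number of times in $J$ which are visible from $y$. Then
\begin{equation}\label{eqn-geom}
\PP\big(R(J)\geq k\big)\leq(1-1/b(t))^k,\qquad k\in\mathbb N.
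\end{equation}
We will use the following consequence of (B2).
\begin{enumerate}
\item[(V)] If a loop has a time which is at least $y$, then all of its times up to $y$ are visible from $y$. Every visible time which lies between two of these is also a time of the loop.
\end{enumerate}

\begin{lem}\label{lem-arc}
Fix $T>0$ and $\zeta\in(0,\mu)$. With high probability, for all times $i<j$ in $[-Tn,Tn]$ which belong to the same loop, this loop has at most $Ab(n)((j-i)/n)^{\mu-\zeta}$ times in $[i,j)$.
\end{lem}

\begin{proof}
By~\eqref{eqn-geom}, the probability that $R(J)>Ab(n)(|J|/n)^{\mu-\zeta}$ for some dyadic interval $J\subset[-Tn,Tn]$ is at most
\[
\sum_{s}\frac{3Tn}{s}\exp\big(-cA(n/s)^{\zeta/2}\big),
\]
where the sum is over powers of two $s\leq3Tn$. This tends to $0$ as $A\to\infty$, uniformly in $n$. Write $[i,j)$ as a union of dyadic intervals with at most two of each length, and apply (V) to the right endpoint of each.
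\end{proof}

Let $\ell_0$ be the length of the loop which has $0$ as one of its times.

\begin{lem}\label{lem-density}
For $t\geq1$ we have $\EE\big[\ell_0^{-1}\mathbf 1_{\ell_0\geq b(t)}\big]\preceq t^{-1}$.
\end{lem}

\begin{proof}
Since $X$ is stationary and loops are finite, the expectation is the limit as $N\to\infty$ of $N^{-1}$ times the expected number of loops of length at least $b(t)$ whose times all lie in $[0,N)$.

Fix $\zeta>0$ with $\frac12<\mu-2\zeta$ and $\mu+2\zeta<1$. For powers of two $s$, set $w_s:=c\min(s/t,t/s)^\zeta$, with $c=c(\zeta)$ chosen so that $\sum_sw_s\leq1/2$. Consider a loop as above, and let $e$ be its last time. Since $b(t)\geq2$, it has at least $b(t)/2$ times in $[0,e)$. This set is a union of dyadic intervals of distinct lengths, so one of them, say $J$, contains at least $w_{|J|}b(t)$ times of the loop. By (V), these times are counted by $R(J)$.

Distinct loops have disjoint sets of times. So the number of loops which are assigned to a given $J$ of length $s$ is at most $\lfloor Y\rfloor\leq\min(Y,Y^2)$, where $Y=R(J)/(w_sb(t))$. By~\eqref{eqn-geom}, $\EE Y\preceq(s/t)^{\mu+2\zeta}$ for $s\geq t$, and $\EE Y^2\preceq(s/t)^{2\mu-4\zeta}$ for $s<t$. The quantity to be bounded is thus at most a constant times
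\[
\sum_{s\geq t}s^{-1}(s/t)^{\mu+2\zeta}+\sum_{s<t}s^{-1}(s/t)^{2\mu-4\zeta}\preceq t^{-1}.\qedhere
\]
\end{proof}

We also need a lower bound on lengths. Call $i$ a \emph{leaf time} if $X_{i-1}$ is a hamburger and $X_i$ is a hamburger order. In this case $x(i-1)$ has degree one in $M$, and is joined to $x(i)$ by an edge of $S$.

\begin{lem}\label{lem-leaves}
Fix $y\in\RR$ and $T,c>0$. With high probability the following holds. If $i_1<i_2<i_3$ are times in $[-Tn,Tn]$ which are visible from $\lfloor yn\rfloor$, and $i_2-i_1$ and $i_3-i_2$ are at least $cn$, then $(i_1,i_3]$ contains at least $A^{-1}b(n)$ visible leaf times.
\end{lem}

\begin{proof}
Number the visible times backward from $\lfloor yn\rfloor$. Their gaps are iid and regularly varying with exponent $\mu<1$. With the index scaled by $b(n)$ and the time by $n$, they converge in the Skorokhod $J_1$ topology to a $\mu$-stable subordinator. Hence with high probability there are at most $Ab(n)$ visible times in $[-Tn,yn]$. By the $J_1$ tightness criterion, with high probability the indices of $i_1$ and $i_3$ differ by at least $A^{-1}b(n)$ for every triple as in the statement.

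A visible leaf time corresponds to a fixed pattern in two consecutive words of the iid sequence of words between visible times. The law of large numbers for the frequency of this pattern holds uniformly over all stretches of at least $A^{-1}b(n)$ among the first $Ab(n)$ words. The lemma follows.
\end{proof}

\subsection{Nested $\F$-intervals}

Let $c_1<c_2<\dots$ be the times $i\geq1$ with $X_i=\F$ and $\phi(i)\leq0$. Let $a_k:=\phi(c_k)$, and set $c_0:=0$ and $a_0:=1$. The $\F$-intervals containing $0$ are the intervals $[a_k,c_k-1]$ for $k\geq1$. Let $\mathcal F_k$ be generated by $a_k$, $c_k$, and the letters in $[a_k,c_k]$. Given $\mathcal F_k$, the remaining letters are iid with their original law. In particular the gaps $c_{k+1}-c_k$ are iid, with $\PP(c_1>t)=u(t)$. The gaps on the left are not iid, but they have comparable tails.

\begin{lem}\label{lem-gaps}
Uniformly in $k\geq0$ and $t\geq1$, we have $\PP(a_k-a_{k+1}>t\mid\mathcal F_k)\asymp u(t)$.
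\end{lem}

\begin{proof}
The word $X(c_k+1,c_{k+1}-1)$ consists of some number $\xi_k$ of hamburger orders and some number $\xi_k^*$ of cheeseburger orders. The pairs $(\xi_k,\xi_k^*)$ are iid. By symmetry we can assume that $X(a_k,c_k)$ consists of $r\geq0$ hamburger orders. Then $a_k-a_{k+1}$ is the least $j$ such that $X(a_k-j,a_k-1)$ contains more than $r+\xi_k$ hamburgers or more than $\xi_k^*$ cheeseburgers.

\emph{Upper bound.} For a word independent of $X$, let $\tau(m)$ be the number of letters which must be read backward until the reduced word contains $m$ cheeseburgers. The gap is stochastically dominated by $\tau(\xi_0^*+1)$. At each of the times $\tau(m)$ the reduced word contains neither a cheeseburger order nor an $\F$, so $\tau$ has iid increments. Take $m:=\lceil1/u(t)\rceil$. By regular variation, $c_m/t$ is tight. The sum $\sum_{k<m}(\xi_k^*+1)$ is at most the number of orders in $X(1,c_m)$, so by~\eqref{eqn-sheffield} it is $O(t^{1/2})$ in probability. By~\eqref{eqn-sheffield} again, the value of $\tau$ at this sum is $O(t)$ in probability. This value is a sum of $m$ independent copies of $\tau(\xi_0^*+1)$. So for some constant $C$,
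\[
\big(1-\PP(\tau(\xi_0^*+1)>Ct)\big)^m\geq1/2 .
\]
Thus $\PP(\tau(\xi_0^*+1)>Ct)\preceq u(t)\preceq u(Ct)$.

\emph{Lower bound.} It suffices to consider large $t$. By~\eqref{eqn-sheffield}, with probability bounded away from $0$ the path $t^{-1/2}(d,d^*)$ on $[0,t]$ stays within distance $1/10$ of a fixed parametrization of the polygonal path
\[
(0,0)\to(0,3)\to(-3,3)\to(3,3)\to(3,-3).
\]
After the first segment the two coordinates are then never simultaneously at their running minima, so none of the times $c_k$ occurs. During the same period each running minimum decreases by at least $t^{1/2}$. So on this event there is $k$ with $c_k\leq t$ and $\xi_k\wedge\xi_k^*\geq t^{1/2}$. The expected number of $k\geq0$ with $c_k\leq t$ is at most $1/u(t)$, and $(\xi_k,\xi_k^*)$ is independent of $c_k$. Hence $\PP(\xi_0\wedge\xi_0^*\geq t^{1/2})\succeq u(t)$.

Independently of $(\xi_k,\xi_k^*)$ and $\mathcal F_k$, the word $X(a_k-t,a_k-1)$ contains at most $t^{1/2}$ burgers of each type with probability bounded away from $0$. Together these two events give $a_k-a_{k+1}>t$.
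\end{proof}

We now cut an arbitrary time interval into pieces, each of which starts and ends on a single loop. Given $i<j$, call $e\in(i,j]$ a \emph{break time} if one of $X_e$ and $X_{\phi(e)}$ is an $\F$ and $\phi(e)\notin(i,j]$. List the break times as $e_1<\dots<e_m$, and set $e_0:=i$ and $e_{m+1}:=j+1$.

The pairs $\{\phi(k),k\}$ with $X_k=\F$ do not interlace. So each of them has either both or neither of its elements in $(e_l,e_{l+1})$, and no $\F$-interval contains exactly one of $e_l$ and $e_{l+1}-1$. By (B2),
\begin{equation}\label{eqn-same-loop}
e_l\text{ and }e_{l+1}-1\text{ are times of the same loop, for each }l\in\{0,\dots,m\}.
\end{equation}

\begin{lem}\label{lem-sum}
For $\theta>1-\mu$ let $\Sigma_\theta(i,j):=\sum_{l=0}^m(e_{l+1}-e_l)^\theta$. For each $K\geq1$ we have $\EE[\Sigma_\theta(i,j)^K]\preceq(j-i)^{K\theta}$.
\end{lem}

\begin{proof}
Let $t=j-i$. The break times which are flexible orders come before those which are burgers. The former are among the times $c_k$ for the word centered at $i$, and the latter are among the times $a_k$ for the word centered at $j$. So with one exception, each difference $e_{l+1}-e_l$ is a gap in one of these two sequences, and it occurs before the first gap larger than $t$.

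Let $1\leq s\leq t$. By Lemma~\ref{lem-gaps}, each gap which is larger than $s$ has conditional probability at least $cu(t)/u(s)$ of being larger than $t$. The same holds for $s=1/2$ if we set $u(1/2):=1$. So the number $N_s$ of differences larger than $s$ is at most one plus the sum of two variables, each of which is stochastically dominated by a geometric variable of mean $Cu(s)/u(t)$. Choose $\zeta>0$ with $1-\mu+\zeta<\theta$. Summing over powers of two $s\in[1/2,t]$ gives
\[
\|\Sigma_\theta(i,j)\|_{L^K}\preceq\sum_ss^\theta\|N_s\|_{L^K}\preceq\sum_ss^\theta(t/s)^{1-\mu+\zeta}\preceq t^\theta.\qedhere
\]
\end{proof}

\section{Regularity of distances inside clusters}\label{sec-labels}

\subsection{Statement and overview of the proof}\label{sec-labels-def}

In each primal cluster $C$, choose a uniformly random vertex $o_C$, independently for different clusters. By (B3), contracting the clusters in $\mathsf T$ leaves a tree. So there is a unique function $\psi$ on the vertices of $M$ with $\psi(x(0))=0$ and the following two properties.
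\begin{enumerate}
\item On each cluster $C$, the function $\psi$ is a constant plus the graph distance in $C$ from $o_C$.
\item $\psi$ takes the same value at the two ends of each edge of $\mathsf T\setminus S$.
\end{enumerate}
We call $\psi$ the \emph{label}, and we set $W(i):=\psi(x(i))$. We define $W^*$ in the same way from the dual clusters. By symmetry, the results of this section also hold for $W^*$.

\begin{prop}\label{prop-holder}
Fix $T>0$ and $\theta\in(0,\mu/2)$. With high probability,
\begin{equation}\label{eqn-holder}
|W(i)-W(j)|\leq A\,b(n)^{1/2}\Big(\frac{|i-j|}{n}\Big)^\theta\qquad\text{for all }i,j\in[-Tn,Tn].
\end{equation}
\end{prop}

In Section~\ref{sec-face} we show that the labels along one loop form a random walk bridge. Together with Section~\ref{sec-lengths}, this gives~\eqref{eqn-holder} for two times of the same loop. In Section~\ref{sec-holder-proof} we add up the contributions of the pieces in~\eqref{eqn-same-loop}. We do not use any cancellation between the pieces, which is why we need~\eqref{eqn-mu}.

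\subsection{Labels along a loop}\label{sec-face}

A loop runs along one face of one primal cluster. As $j$ runs through its times, $x(j)$ follows the boundary walk of this face, with repetitions. So the cyclic sequence of its labels has increments in $\{-1,0,1\}$. The \emph{bridge} of the loop is the sequence of non-zero increments.

\begin{lem}\label{lem-bridge}
Consider the loop through time $0$, read starting from time $0$. Conditionally on its length $\ell_0$ and on the number $m$ of steps of its bridge, the bridge is uniform among the sequences in $\{\pm1\}^m$ with sum zero.
\end{lem}

\begin{proof}
First consider an FK planar map with a fixed finite number of edges, rooted at a corner. Let $C$ be the cluster of the root vertex, viewed as a rooted planar map. The decorated map is obtained by gluing into each face of $C$ a decorated map of a polygon of the same degree. The set of allowed fillings of a face depends only on its degree, and on whether it is the root face. The number of loops and the number of edges are sums of contributions from the fillings. The length of the root loop depends only on the filling of the root face.

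Therefore, given the length of the root loop, the degree $k$ of the root face of $C$, and the multiset of its other face degrees, $C$ is uniform among rooted maps with these degrees. Clusters and loops are finite, so this property passes to the local limit. By Euler's formula all such maps have the same number of vertices. Hence $(C,o_C)$ is uniform among rooted and pointed maps with these degrees.

We now use the bijection of~\cite{BDG} in the form given in~\cite{BG}. A rooted and pointed planar map with root face of degree $k$ corresponds to a path of $k$ steps in $\{-1,0,1\}$ with sum zero, together with a mobile for each down step and a half-mobile for each level step. The path records the increments of the distance to the marked vertex along the root face. The other faces correspond to the black vertices of the mobiles and half-mobiles, which determine their degrees. The mobiles and half-mobiles are arbitrary, with labels taken modulo translation. So the number of maps with given degrees and a given path is unchanged when the steps of the path are permuted. This proves the lemma.
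\end{proof}

We will apply this lemma to many loops at once as follows. Let $\mathcal B$ be a property of the length and the cyclic bridge of a loop. Weighting each time by the inverse length of its loop and using stationarity, we get
\begin{equation}\label{eqn-count}
\EE\big[\#\{\text{loops with property $\mathcal B$ and all times in }[-Tn,Tn]\}\big]\leq(2Tn+1)\,\EE\big[\ell_0^{-1}\mathbf 1_{\mathcal B}\big],
\end{equation}
where the indicator refers to the loop through time $0$. By Lemma~\ref{lem-density} and since $\mu>1/2$,
\begin{equation}\label{eqn-count2}
n\,\EE\big[\ell_0^{-1}\mathbf 1_{\ell_0\geq k}\big]\preceq1+(b(n)/k)^2,\qquad k\geq1.
\end{equation}

\begin{lem}\label{lem-one-loop}
Fix $T>0$ and $\theta\in(0,\mu/2)$. With high probability,~\eqref{eqn-holder} holds for all $i,j\in[-Tn,Tn]$ which are times of the same loop.
\end{lem}

\begin{proof}
By part (4) of Theorem~\ref{thm-gms} and Lemma~\ref{lem-arc}, we can increase $T$ and consider only loops whose times all lie in $[-Tn,Tn]$ and whose length is at most $A_0b(n)$, for a fixed $A_0\geq1$.

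Fix a small $\zeta>0$, and let $k\leq A_0b(n)$ be a power of two. Call such a loop $k$-bad if its length is at least $k$, and some run of at most $2k$ consecutive steps of its bridge has sum larger than $Ab(n)^{1/2}(k/b(n))^{1/2-\zeta}$ in absolute value. We use Lemma~\ref{lem-bridge} and the maximal form of Hoeffding's inequality for sampling without replacement. They show that given $\ell_0$, the loop through time $0$ is $k$-bad with probability at most
\[
C\,\frac{A_0b(n)}{k}\exp\big(-cA^2(b(n)/k)^{2\zeta}\big).
\]
By~\eqref{eqn-count} and~\eqref{eqn-count2}, the expected number of loops which are $k$-bad for some $k$ is at most a constant times
\[
\sum_k\Big(\frac{A_0b(n)}{k}\Big)^3\exp\big(-cA^2(b(n)/k)^{2\zeta}\big).
\]
This tends to $0$ as $A\to\infty$, uniformly in $n$. So with high probability the label changes by at most $Ab(n)^{1/2}(m/b(n))^{1/2-\zeta}$ along every loop arc with $m$ steps. Lemma~\ref{lem-arc} now gives~\eqref{eqn-holder} with exponent $(\mu-\zeta)(1/2-\zeta)$, which exceeds $\theta$ for small $\zeta$.
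\end{proof}

The next lemma will show that the limit of $W$ is non-degenerate.

\begin{lem}\label{lem-min}
Fix $T,c>0$. With high probability the following holds for every loop of length at most $b(n)/c$ whose times all lie in $[-Tn,Tn]$. Let $i,j$ be times of the loop such that each of the two arcs between them contains at least $cb(n)$ steps of the bridge. Then $W(i)\vee W(j)$ exceeds the minimal label of the loop by at least $A^{-1}b(n)^{1/2}$.
\end{lem}

\begin{proof}
The bridge of such a loop has between $2cb(n)$ and $b(n)/c$ steps. A rescaled uniform bridge converges to a Brownian bridge, which a.s.\ attains its minimum at a single point of the circle. So by Lemma~\ref{lem-bridge}, the conditional probability given $\ell_0$ that the loop through time $0$ violates the conclusion tends to $0$ as $n\to\infty$ and then $A\to\infty$, uniformly in $\ell_0$. We conclude by~\eqref{eqn-count} and~\eqref{eqn-count2}.
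\end{proof}

\subsection{Proof of Proposition~\ref{prop-holder}}\label{sec-holder-proof}

By~\eqref{eqn-mu} we can choose $\theta'$ with $\theta\vee(1-\mu)<\theta'<\mu/2$. At a break time $e$ we have $W(e-1)=W(e)$. Indeed, if the burger involved is a cheeseburger then $x(e-1)=x(e)$, and otherwise these two vertices are joined by an edge of $\mathsf T\setminus S$. By~\eqref{eqn-same-loop} and Lemma~\ref{lem-one-loop}, with high probability
\[
|W(i)-W(j)|\leq A\,b(n)^{1/2}\,n^{-\theta'}\,\Sigma_{\theta'}(i,j)\qquad\text{for all $i<j$ in }[-Tn,Tn].
\]
Choose $K$ with $K(\theta'-\theta)>1$. By Lemma~\ref{lem-sum}, the probability that $n^{-\theta'}\Sigma_{\theta'}(i,i+s)>A(s/n)^\theta$ for some dyadic interval $[i,i+s)\subset[-Tn,Tn]$ is at most a constant times
\[
A^{-K}\sum_s\frac ns\Big(\frac sn\Big)^{K(\theta'-\theta)}\preceq A^{-K}.
\]
So with high probability~\eqref{eqn-holder} holds for the endpoints of all of these dyadic intervals. A general interval is a union of dyadic intervals with at most two of each length, and the proposition follows by summing a geometric series. \qed

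\section{Dimension of barriers}\label{sec-barriers}

Throughout this section we use the coupling of Theorem~\ref{thm-gms}, extended to include $(h,\eta)$ and the marked vertices of the clusters. A superscript or subscript $n$ refers to the word $X^n$.

\subsection{Convergence of the loops}

The \emph{position} of the edge $\lambda^n(i)$ is the point $\eta(i/n)$. Suppose $\lambda^n(i_n)$ and $\lambda^n(j_n)$ share a vertex and $(i_n,j_n)/n\to(s,t)$. Then $\eta(s)=\eta(t)$ by (B1) and (L1). So for each $T$, edges with times in $[-Tn,Tn]$ which share a vertex have positions which differ by $o(1)$, uniformly. We can thus also speak of the position of a vertex, up to an error $o(1)$. The diameter of a set of edges means the diameter of the set of their positions.

We say that discrete loops $\LL_n$ \emph{converge} to the loop $\LL=\eta|_{S_I}$ of $\Gamma$ if their sets of times, rescaled by $n^{-1}$, converge to $S_I$ in the Hausdorff metric. We also write $S_\LL$ for $S_I$.

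\begin{lem}\label{lem-loops}
Almost surely, the following hold.
\begin{enumerate}
\item Suppose that along a sequence of $n$, the loop $\LL_n$ has a time in $[-Tn,Tn]$ and has diameter bounded away from $0$. Then a subsequence converges to a loop of $\Gamma$.
\item Each loop of $\Gamma$ is the limit of a sequence of discrete loops.
\item Two sequences of discrete loops with the same limit agree for large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that the rescaled $\F$-intervals $I_n$ of the loops $\LL_n$ converge to a cone interval $I$. By part (3) of Theorem~\ref{thm-gms}, a compact subset of $I\setminus S_I$ is eventually covered by smaller $\F$-intervals. So all limit points of the times of $\LL_n$ lie in $S_I$.

Suppose that some $s\in S_I$ stays at positive distance from the times of $\LL_n$ along a subsequence. Then $s$ is interior to a limit of maximal proper $\F$-subintervals of $I_n$. This limit is a cone interval, and since $s\in S_I$ it must be $I$ itself. We conclude that after passing to a subsequence, the times of $\LL_n$ converge either to $S_I$ or to the two endpoints of $I$. In the second case the diameter of $\LL_n$ tends to $0$.

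In the setting of (1), the intervals $I_n$ are bounded by part (4) of Theorem~\ref{thm-gms}. Their lengths are bounded below by continuity of $\eta$. So a subsequence converges to a cone interval, and (1) follows from the previous paragraph.

For (2), let $\LL=\eta|_{S_I}$ be non-constant. The set $I\setminus S_I$ is dense in $I$ and is not a single interval. Choose rationals $a<a'$ in two different components of it, and let $I_n$ be the smallest rescaled $\F$-interval containing both. By part (3) of Theorem~\ref{thm-gms}, every subsequential limit of $I_n$ is contained in $I$. It is a cone interval containing $a$ and $a'$, so it equals $I$. By minimality, the loop of $I_n$ has a time between $a$ and $a'$. This excludes the second case above, and proves (2).

For (3), note that the times of one discrete loop all lie in a single cyclic gap between the times of any other. Two such sets cannot converge to a common limit with three or more points.
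\end{proof}

\begin{lem}\label{lem-connector}
Almost surely, the following holds. If $(i_n,j_n)/n\to(s,t)$ and $\eta(s)=\eta(t)=z$, then $\lambda^n(i_n)$ and $\lambda^n(j_n)$ belong to a connected set of edges of $Q^n$ whose positions tend uniformly to $z$.
\end{lem}

\begin{proof}
Consecutive edges share a vertex, so the lemma holds if $s=t$. By (L1) and symmetry, it suffices to treat the case when $s<t$ and $U(s)=U(t)=\min_{[s,t]}U$. Local minima of $U$ have distinct values, so after splitting $[s,t]$ at most once we can assume that $U>U(s)$ on $(s,t)$.

Fix a small $\zeta>0$. For large $n$, the minimum $y_n$ of $d^n$ on $[n(s+\zeta),n(t-\zeta)]$ is larger than $d^n(i_n)$ and $d^n(j_n)$. Let $i_n'$ be the last time before this interval at which $d^n=y_n-1$, and let $j_n'$ be the first such time after it. By (B1), $x^n(i_n')=x^n(j_n')$. So the edges with times in $[i_n,i_n']\cup[j_n',j_n]$ form a connected set. Now let $\zeta\to0$ slowly.
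\end{proof}

\subsection{The limiting label function}

\begin{prop}\label{prop-limit}
Almost surely, there is a (random) subsequence along which $b(n)^{-1/2}W^n(\lfloor n\,\cdot\rfloor)$ converges uniformly on compact sets to a function $f:\RR\to\RR$ with the following properties.
\begin{enumerate}
\item $f$ is locally $\theta$-H\"older continuous for every $\theta<\kappa/16$.
\item For each $\LL\in\Gamma$, the times at which $f|_{S_\LL}$ attains its minimum all have the same image under $\eta$.
\end{enumerate}
Along the same subsequence, the dual labels converge to a function $f^*$ with the same properties.
\end{prop}

\begin{proof}
Consider the statements of Proposition~\ref{prop-holder} and Lemmas~\ref{lem-arc},~\ref{lem-leaves}, and~\ref{lem-min} and their duals, for all rational values of the parameters. This is a countable list. Given $\ep>0$, choose $A_k$ and $n_k$ such that the $k$th statement holds with constant $A_k$ with probability at least $1-\ep2^{-k}$ for $n\geq n_k$. Let $E_n$ be the event that this happens for every $k$ with $n_k\leq n$. By Fatou's lemma, $E_n$ occurs infinitely often with probability at least $1-\ep$. So a.s.\ there is a subsequence along which each statement eventually holds with a fixed constant. By the Arzel\`a--Ascoli theorem we can pass to a further subsequence along which the labels converge, and (1) holds since $\mu/2=\kappa/16$.

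Suppose that $s,s'\in S_\LL$ are two minimizers with $\eta(s)\neq\eta(s')$. Let $\LL_n\to\LL$, and let $i_n,j_n$ be times of $\LL_n$ with $(i_n,j_n)/n\to(s,s')$. Each of the two arcs of $\LL$ between $s$ and $s'$ is non-constant. So it contains, in its interior, times $s_1<s_2<s_3<s_4$ of $S_\LL$ with $S_\LL\cap[s_1,s_4]$ contained in the arc. Take a rational $y\in(s_3,s_4)$. By (V) and Lemma~\ref{lem-leaves}, the corresponding arc of $\LL_n$ contains at least $cb(n)$ leaf times for some $c>0$. An edge which ends at a vertex of degree one has label increment $\pm1$, so each leaf time gives a step of the bridge.

By Lemma~\ref{lem-arc}, $\LL_n$ has length $O(b(n))$. Lemma~\ref{lem-min} now shows that $f(s)\vee f(s')>\min_{S_\LL}f$, a contradiction.
\end{proof}

In the next subsection we fix a realization, and a subsequence as in Proposition~\ref{prop-limit}. The conclusion, Proposition~\ref{prop-quantum}, involves only $\eta$ and $\Gamma$, so it does not matter that $f$ might depend on the subsequence.

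\subsection{Barriers meet level sets}

The functions $f$ and $f^*$ are functions of time, and need not descend to the plane. The next lemma shows that one of them has a well-defined value at each point where two given loops touch. We do not need to know whether the approximating discrete loops actually touch there.

\begin{lem}\label{lem-contact}
Let $\LL,\LL'\in\Gamma$ be distinct loops which intersect, and let $\LL_n\to\LL$ and $\LL_n'\to\LL'$. For large $n$ the loops $\LL_n$ and $\LL_n'$ bound a common cluster $C_n$.

Suppose that $C_n$ is primal along a subsequence. Let $i_n$ and $j_n$ be times of $\LL_n$ and $\LL_n'$ with $(i_n,j_n)/n\to(s,s')$ and $\eta(s)=\eta(s')$. Then along this subsequence, $x^n(i_n)$ and $x^n(j_n)$ are joined by a path in $C_n$ on which $b(n)^{-1/2}\psi^n$ tends uniformly to $f(s)$. In particular $f(s)=f(s')$.
\end{lem}

\begin{proof}
By (L3) there are two distinct points $z_1,z_2\in\LL\cap\LL'$. By Lemma~\ref{lem-connector}, a discrete loop which separates $\LL_n$ from $\LL_n'$ has edges with positions within $o(1)$ of both points. If such loops existed for infinitely many $n$, then by Lemma~\ref{lem-loops} a subsequence would converge to a third loop of $\Gamma$ through $z_1$. This contradicts (L3). So for large $n$ no loop separates $\LL_n$ from $\LL_n'$, which is the first assertion.

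Let $z=\eta(s)$. By Lemma~\ref{lem-connector} there is a path in $Q^n$ from $x^n(i_n)$ to $x^n(j_n)$ whose positions tend uniformly to $z$. Consider its part between two consecutive visits to vertices of $C_n$. The first and last edges of this part are crossed by the same loop bounding $C_n$, and they divide that loop into two arcs. We claim that the smaller of the two diameters tends to $0$, uniformly over all such parts. If not, Lemma~\ref{lem-loops} would give a loop of $\Gamma$ with a double point at $z$, again contradicting (L3).

Replace each part by the primal endpoints of the edges of the smaller arc. We get a path in $C_n$ whose vertices are of the form $x^n(k)$ with $\eta(k/n)\to z$ uniformly. The times $k/n$ approach the finite set $\eta^{-1}(z)$, so the rescaled labels on the path approach a finite set of values. Consecutive rescaled labels differ by at most $b(n)^{-1/2}$. Hence they all approach the same value.
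\end{proof}

\begin{lem}\label{lem-levels}
Let $\LL,\LL'\in\Gamma$ be distinct loops which intersect. There are $T>0$, numbers $r_0<r_1$, and a function $\hat f\in\{f,f^*\}$ with the following property. Let $P$ be a barrier, with $O_1$ and $O_2$ as in Definition~\ref{def-barrier}, such that $\LL$ meets $O_1$ and $\LL'$ does not. Then
\[
(r_0,r_1)\subset\hat f\big(\eta^{-1}(P)\cap[-T,T]\big).
\]
\end{lem}

\begin{proof}
Let $\LL_n,\LL_n',C_n$ be as in Lemma~\ref{lem-contact}. After passing to a subsequence and using symmetry, we can assume that $C_n$ is primal, and we take $\hat f=f$. By (B3) and part (4) of Theorem~\ref{thm-gms}, there is $T$ such that for large $n$ the cluster $C_n$ is visited only during $[-Tn,Tn]$.

Since $\LL\cap\LL'$ is infinite, it contains a point $z$ which is not the minimum point given by part (2) of Proposition~\ref{prop-limit} for either loop. Write $z=\eta(s)=\eta(s')$ with $s\in S_\LL$ and $s'\in S_{\LL'}$, and choose $i_n,j_n$ as in Lemma~\ref{lem-contact}. Then
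\[
r_1:=f(s)=f(s')\ >\ r_0:=\max\Big(\min_{S_\LL}f,\ \min_{S_{\LL'}}f\Big).
\]

Fix $r\in(r_0,r_1)$, and take $n$ large. The vertices of $C_n$ with label at most $rb(n)^{1/2}$ form a ball centered at $o_{C_n}$. This ball is connected, and it contains a vertex on $\LL_n$ and a vertex on $\LL_n'$. By Lemma~\ref{lem-contact}, $x^n(i_n)$ and $x^n(j_n)$ lie in the same connected component $V_n$ of its complement in $C_n$.

Both $V_n$ and $C_n\setminus V_n$ are connected, so the edges between them form a simple cycle in the planar dual of $C_n$. The faces bounded by $\LL_n$ and $\LL_n'$ each have vertices in both sets, so they lie on this cycle. We follow the cycle from the first of these faces to the second. This gives loops
\[
\LL_n=G_0,\ G_1,\ \dots,\ G_m=\LL_n'
\]
and vertices $w_1,\dots,w_m$ of $C_n$ such that $w_l$ lies on both $G_{l-1}$ and $G_l$ and has label within $1$ of $rb(n)^{1/2}$. By compactness, the positions of all of the $w_l$ are within $o(1)$ of the compact set
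\[
K:=\eta\big(\{t\in[-T,T]:f(t)=r\}\big).
\]

We must show that $K$ meets $P$. If it does not, then $K$ is the union of the two disjoint compact sets $K_1:=K\cap O_1$ and $K_2:=K\cap O_2$. The loop $\LL$ meets $O_1$, so it avoids $K_2$, and hence $w_1$ is within $o(1)$ of $K_1$. The loop $\LL'$ avoids $K_1$, so $w_m$ is within $o(1)$ of $K_2$. Thus there is an $l$ such that $w_l$ is within $o(1)$ of $K_1$ and $w_{l+1}$ is within $o(1)$ of $K_2$. By Lemma~\ref{lem-loops}, the loops $G_l$ converge along a subsequence to a loop of $\Gamma$ which meets both $K_1$ and $K_2$. This contradicts the assumption that $P$ is a barrier.
\end{proof}

\begin{prop}\label{prop-quantum}
Almost surely, for each $\theta\in(0,\kappa/16)$ and all open disks $D_1,D_2$,
\[
\inf\big\{\HH^\theta(\eta^{-1}(P)):P\text{ is a barrier between $D_1$ and $D_2$}\big\}>0.
\]
\end{prop}

\begin{proof}
By (L3) there is a finite chain of distinct loops, in which consecutive loops intersect, whose first loop meets $D_1$ and whose last loop meets $D_2$. For any barrier $P$ between the two disks, the first loop meets $O_1$ and the last does not. So Lemma~\ref{lem-levels} applies to one of the finitely many consecutive pairs. If $A$ is the $\theta$-H\"older constant of $\hat f$ on $[-T,T]$ for this pair, then $r_1-r_0\leq A\,\HH^\theta(\eta^{-1}(P))$.
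\end{proof}

\subsection{Proof of Theorem~\ref{thm-cle}}

It remains to convert Proposition~\ref{prop-quantum} into a Euclidean statement. This is the first moment half of the KPZ relation of~\cite{GHM}. We give the argument, since we need a bound which is uniform over barriers.

It suffices to consider disks with rational centers and radii, and hence a fixed triple $D_1,D_2,D$. By translation and scale invariance of $\Gamma$, we can assume that the concentric disk $3D$ is at positive distance from $0$ and from the unit circle, and lies inside the latter. Set
\[
\chi(\theta):=\Big(2+\frac{\gamma^2}2\Big)\theta-\frac{\gamma^2}2\theta^2 .
\]
Since $\kappa/16=\gamma^{-2}$, we have $\chi(\kappa/16)=\frac12+\frac{3\kappa}{32}$. Choose $\theta<\kappa/16$ and $\zeta>0$ such that $\chi(\theta)-2\zeta\geq\alpha$.

For a small dyadic square $\Lambda\subset2D$, let $|\Lambda|$ be its side length and let $3\Lambda$ be the concentric open square with three times the side. Let $N(\Lambda)$ be the number of components of $\eta^{-1}(3\Lambda)$ which meet $\eta^{-1}(\Lambda)$. Each of them is an interval of length at most $\mathcal A_h(3\Lambda)$, so
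\begin{equation}\label{eqn-cover}
\HH^\theta\big(\eta^{-1}(\Lambda)\big)\leq N(\Lambda)\,\mathcal A_h(3\Lambda)^\theta .
\end{equation}
Let $\mathcal G$ be the $\sigma$-algebra generated by $\eta$ modulo parametrization. By~\cite[Proposition 3.4]{GHM}, a.s.\ for all small $r$, each segment of $\eta$ in $3D$ with diameter at least $r$ contains a disk of radius $r^{1+\zeta}$. Disjoint time intervals have images with disjoint interiors. So there is a finite $\mathcal G$-measurable $A$ such that $N(\Lambda)\leq A|\Lambda|^{-2\zeta}$ for all $\Lambda$. Also $h$ is independent of $\mathcal G$, so the standard moment estimate for Gaussian multiplicative chaos~\cite{RV} gives
\[
\EE\big[\mathcal A_h(3\Lambda)^\theta\mid\mathcal G\big]\preceq|\Lambda|^{\chi(\theta)}.
\]
Hence the right side of~\eqref{eqn-cover} has conditional expectation at most $CA|\Lambda|^\alpha$ given $\mathcal G$.

Let $D_1',D_2'$ be concentric with $D_1,D_2$ and have half their radii. Let $E$ be the event that for each $k$ there is a finite family $\mathcal Q_k$ of closed dyadic squares in $2D$, with $\sum_{\Lambda\in\mathcal Q_k}|\Lambda|^\alpha\leq2^{-k}$, whose union $P_k$ is a barrier between $D_1'$ and $D_2'$. A compact superset of a barrier is again a barrier, provided it avoids the two disks. So $E$ occurs whenever the infimum in Theorem~\ref{thm-cle} is zero.

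There are countably many finite families of dyadic squares, and $\Gamma$ is $\mathcal G$-measurable. So $E\in\mathcal G$, and on $E$ we can choose the families $\mathcal Q_k$ in a $\mathcal G$-measurable way. On $E$ we then have
\[
\EE\Big[\sum_k\sum_{\Lambda\in\mathcal Q_k}N(\Lambda)\mathcal A_h(3\Lambda)^\theta\ \Big|\ \mathcal G\Big]\leq CA\sum_k2^{-k}<\infty,
\]
where the sum is over all large $k$. By~\eqref{eqn-cover}, $\HH^\theta(\eta^{-1}(P_k))\to0$ a.s.\ on $E$. Proposition~\ref{prop-quantum} shows that $\PP(E)=0$. \qed

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).

\bibitem{BLR} N.~Berestycki, B.~Laslier, and G.~Ray. Critical exponents on Fortuin--Kasteleyn weighted planar maps. \emph{Comm. Math. Phys.} 355 (2017).

\bibitem{BCM} O.~Bernardi, N.~Curien, and G.~Miermont. A Boltzmann approach to percolation on random triangulations. \emph{Canad. J. Math.} 71 (2019).

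\bibitem{BHS} O.~Bernardi, N.~Holden, and X.~Sun. Percolation on triangulations: a bijective path to Liouville quantum gravity. \emph{Mem. Amer. Math. Soc.} 289 (2023).

\bibitem{BGH} M.~Bhatia, E.~Gwynne, and B.~Harper. Dimension lower bounds in random geometry via Lipschitz functions. arXiv:2606.10496.

\bibitem{BBG} G.~Borot, J.~Bouttier, and E.~Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} 45 (2012).

\bibitem{BDG} J.~Bouttier, P.~Di~Francesco, and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11 (2004).

\bibitem{BG} J.~Bouttier and E.~Guitter. Planar maps and continued fractions. \emph{Comm. Math. Phys.} 309 (2012).

\bibitem{CN} F.~Camia and C.~M. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268 (2006).

\bibitem{Chen} L.~Chen. Basic properties of the infinite critical-FK random map. \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017).

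\bibitem{CMR} N.~Curien, G.~Miermont, and A.~Riera. The scaling limit of planar maps with large faces. Preprint, 2025.

\bibitem{DHS} M.~Damron, J.~Hanson, and P.~Sosoe. Strict inequality for the chemical distance exponent in two-dimensional critical percolation. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{DMMY} I.~\DJ{}ankovi\'c, M.~Markering, J.~Miller, and Y.~Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.

\bibitem{DG} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374 (2020).

\bibitem{DMS} B.~Duplantier, J.~Miller, and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).

\bibitem{GHM} E.~Gwynne, N.~Holden, and J.~Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.} 48 (2020).

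\bibitem{GHS19} E.~Gwynne, N.~Holden, and X.~Sun. A distance exponent for Liouville quantum gravity. \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{GHS23} E.~Gwynne, N.~Holden, and X.~Sun. Mating of trees for random planar maps and Liouville quantum gravity: a survey. \emph{Panoramas et Synth\`eses} 59 (2023).

\bibitem{GMS} E.~Gwynne, C.~Mao, and X.~Sun. Scaling limits for the critical Fortuin--Kasteleyn model on a random planar map I: cone times. arXiv:1502.00546.

\bibitem{GMQ} E.~Gwynne, J.~Miller, and W.~Qian. Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.} (2021).

\bibitem{KZ} H.~Kesten and Y.~Zhang. The tortuosity of occupied crossings of a box in critical percolation. \emph{J. Stat. Phys.} 70 (1993).

\bibitem{Lar} T.~A. Larsson. Possibly exact fractal dimensions from conformal invariance. \emph{J. Phys. A} 20 (1987).

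\bibitem{LGM} J.-F. Le~Gall and G.~Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.} 39 (2011).

\bibitem{MSW} J.~Miller, S.~Sheffield, and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017).

\bibitem{MW} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem{MY} J.~Miller and Y.~Yuan. Existence and uniqueness of the conformally covariant geodesic metric on non-simple conformal loop ensemble gaskets. Preprint, 2025.

\bibitem{MZ} G.~J. Morrow and Y.~Zhang. The sizes of the pioneering, lowest crossing and pivotal sites in critical percolation on the triangular lattice. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem{OAI1} OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, github.com/openai/math, 2026.

\bibitem{OAI2} OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprint, github.com/openai/math, 2026.

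\bibitem{RV} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).

\bibitem{Sch07} O.~Schramm. Conformally invariant scaling limits: an overview and a collection of problems. In \emph{Proceedings of the International Congress of Mathematicians (Madrid, 2006)}, Vol.~I, 2007.

\bibitem{She09} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009).

\bibitem{She16} S.~Sheffield. Quantum gravity and inventory accumulation. \emph{Ann. Probab.} 44 (2016).

\bibitem{ZYDZ} Z.~Zhou, J.~Yang, Y.~Deng, and R.~M. Ziff. Shortest-path fractal dimension for percolation in two and three dimensions. \emph{Phys. Rev. E} 86 (2012).

\end{thebibliography}

\end{document}
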